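\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\def\real{\mathbb R}
\def\haus{{\mathcal H}}
\def\sfam{{\mathcal S}}
\def\tfam{{\mathcal T}}
\def\capa{\operatorname{cap}}
\def\dist{\operatorname{dist}}

\title{\bf Harmonic Measure without Dimension Drop \\
for Regular Cantor Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\thmref}[1]{Theorem~\ref{#1}}
\newcommand{\lemref}[1]{Lemma~\ref{#1}}
\newcommand{\propref}[1]{Proposition~\ref{#1}}

\numberwithin{equation}{section}

\begin{document}

\maketitle

\begin{abstract}
For every $s$ with $n-2<s<n-1$, an Ahlfors regular Cantor set of dimension $s$ is
constructed in $\real^n$ whose harmonic measure is comparable to Hausdorff measure.
The set can be placed in a hyperplane when $s<n-3/2$. Both ranges are sharp, and both
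come from one theorem valid for all symmetric uniformly elliptic operators.
\end{abstract}

\vskip 25pt

2020 Mathematics Subject Classification 31B15, 31A15, 28A78, 35J25

\section{Introduction}

The size of the sets which carry harmonic measure has been studied from many directions.
These include conformal mapping and potential theory in the plane \cite{JW,Makarov},
estimates and counterexamples in higher dimensions \cite{Bourgain,Wolff}, and the theory
of rectifiability surveyed in \cite{Tolsa26}. For fractal boundaries the usual finding
is a 'dimension drop': harmonic measure is carried by a set of smaller dimension than
the boundary.

This paper determines the dimensions in which Ahlfors regularity alone forces the drop.
A closed set $E\subset\real^n$ with more than one point is $s$-regular if
\[ C^{-1}r^s\le \haus^s(E\cap B(x,r))\le Cr^s,\quad x\in E,\quad 0<r\le {\rm diam}\,E .\]
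The dimension of a measure is the least Hausdorff dimension of a set of full measure.
Regular sets with $s\le n-2$ are polar, so the question concerns $s>n-2$.

Carleson \cite{Carleson} began the study of harmonic measure on self-similar Cantor sets,
and the drop was established for many self-similar and self-conformal sets in
\cite{Batakis,MV,UZ,Volberg}. Azzam \cite{Azzam} proved it for regular boundaries with
$s>n-1$. Tolsa \cite{Tolsa24} proved it for regular subsets of a hyperplane with
$n-3/2\le s<n-1$. In the other direction, David, Jeznach and Julia \cite{DJJ} found
regular planar Cantor sets of small dimension whose harmonic measure is comparable to
Hausdorff measure. Their method reaches dimensions of roughly $1/4$ on a line and $0.4$
in the plane, and theirs is the closest earlier work. These papers leave two questions,
which to my knowledge have remained open. Does the drop occur for all regular sets once
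$s<n-1$ is close enough to $n-1$? Is the number $n-3/2$ in Tolsa's theorem sharp?

The first answer is no and the second is yes, for every $n\ge2$. Both follow from
\thmref{main}. Given any $d$-regular set $X\subset\real^n$ and any $s$ with
\begin{equation}\label{range}
n-2<s<\frac{d+n-2}{2},
\end{equation}
that theorem produces an $s$-regular Cantor set $E\subset X$ whose harmonic measure lies
between two constant multiples of $\haus^s|_E$. The choice $X=\real^n$ gives all $s$ in
$(n-2,n-1)$, and a hyperplane gives all $s$ in $(n-2,n-3/2)$. The Laplacian may be
replaced by any symmetric uniformly elliptic operator in divergence form with measurable
coefficients. This complements \cite{DM}, where a Cantor set is fixed and an operator is
built to suit it. The sets found here are not claimed to be self-similar.

The point of view comes from Carlson's work on infinite quantum graphs \cite{Carlson}.
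A totally disconnected boundary has no normal derivative. Carlson replaces it by the
current through a clopen set, computed with a test function which is locally constant
near the boundary. He evaluates these currents on finite approximations and proves
that they are symmetric. Here the graph is replaced by a tree of balls. Symmetry
identifies the harmonic measure of a clopen set with a current, and the task becomes
to prune the tree so that all branches of one generation draw comparable currents.

The pruning uses two finite extremal problems. Minimizing capacity minus a multiple of
the number of balls removes those which draw too much current. This is a discrete form of
an argument of Alt and Caffarelli \cite{AC}, which has known versions for thin sets
\cite{CRS} and measurable coefficients \cite{PT}. Maximizing an expression of the same
form, in the spirit of Fekete points, then removes the balls which draw too little.
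As in \cite{DJJ}, each generation corrects the errors left by the previous one.

The second section reviews elliptic equations and introduces the tree of balls.
The third section defines currents and relates them to harmonic measure. The two
extremal problems are treated in the fourth section. The final section constructs the
Cantor sets and discusses sharpness. The theorems of Azzam and Tolsa are used only in
that last discussion.

\section{Foundations}

This section fixes notation and lists the standard facts which will be needed.
A tree of well separated balls is then attached to a regular set. Sufficiently large
families of children of a ball are shown to have capacity comparable to that of the ball.

\subsection{Forms and solutions}

Let $n\ge2$, and let $A(x)$ be a real symmetric measurable matrix function on $\real^n$ with
$\kappa^{-1}|\xi|^2\le A\xi\cdot\xi\le\kappa|\xi|^2$. For an open set $V$ put
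\[ Q_V(f,g)=\int_V A\nabla f\cdot\nabla g,\quad Q_V(f)=Q_V(f,f).\]
The subscript is omitted when the domain is clear. A {\it solution} in $V$ is a function
$f\in H^1_{loc}(V)$ with $Q(f,\phi)=0$ for all $\phi\in C_c^\infty(V)$.

The following facts may be found in \cite[Chapter 8]{GT} and \cite{HKM}.
Solutions are continuous, and they obey the maximum principle and the inequalities of
Harnack and Caccioppoli, with scale invariant constants depending on $n$ and $\kappa$.
If $V$ is bounded and $f\in H^1(V)$, there is a unique solution $h$ with
$h-f\in H^1_0(V)$, and it minimizes $Q_V$ on $f+H^1_0(V)$. For smooth $f$, this solution
takes its boundary values continuously on any boundary component which is an isolated sphere.
A function in $H^1(V)\cap C(\overline V)$ which vanishes on $\partial V$ belongs to $H_0^1(V)$.
Functions in $H^1_0(V)$ are extended by zero.

For smooth $f$ one has $h(x)=\int f\,d\omega^x_V$, where $\omega_V^x$ is a probability
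measure on $\partial V$. It will be called harmonic measure for every choice of $A$.
If $E$ is compact, the harmonic measure of $\real^n\setminus E$ is the increasing limit
\[ \omega^x(Y)=\lim_{R\to\infty}\omega^x_{B(0,R)\setminus E}(Y),\quad Y\subset E .\]
For $A=I$ this is the classical harmonic measure.

\subsection{A tree of balls}

Fix a $d$-regular set $X$ with regularity constant $C_X$, where $n-2<d\le n$.
Translations and dilations do not change $\kappa$ or $C_X$, so assume that $0\in X$ and
${\rm diam}\,X\ge10$. A parameter $0<\delta\le1/10$ will be chosen in the last section. Put
\[ \ell=\log(3/\delta),\quad \alpha=\frac{d-n+2}{2}.\]
The letters $c$ and $C$, with or without numerical subscripts, denote positive constants
which depend only on $n,\kappa,d$ and $C_X$. {\it They never depend on $\delta$.}

If $B$ is a closed ball of radius $\rho$ and $a>1$, then $aB$ is the concentric open
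ball of radius $a\rho$. The root of the tree is the closed unit ball $B_0$.
Given a ball $B$ of the tree, with center $x_B\in X$ and radius $\rho$, choose a maximal
subset of $X\cap\overline B(x_B,\rho/2)$ whose points have mutual distances at least
$10\delta\rho$. The {\it children} of $B$ are the closed balls of radius $\delta\rho$
centered at these points.

Balls of generation $k$ have radius $\delta^k$. If $B'$ is a child of $B$, then
$5B'\subset B$. Within each generation the balls $5B'$ are pairwise disjoint.
Comparing $\haus^d$ measures gives two counting estimates. The ball $B$ has at least
$c_0\delta^{-d}$ children, and for $\delta\rho\le r\le\rho$ any ball of radius $r$ meets at
most $C(r/\delta\rho)^d$ of them.

\subsection{Thick sets}

Say that $T$ is {\it thick} in the tree ball $B$ if $T=B$, or if $T$ is the union of at
least $c_0\delta^{-d}/2$ children of $B$.

\begin{lem}\label{frostman}
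Suppose $T$ is thick in a ball $B$ of radius $\rho$, and $U\supset 3B$ is an open ball of
radius $R$. If $v\in H^1_0(U)$ and $v\ge b\ge0$ on $T$, then
\[ Q(v)\ge \frac{c\,\rho^{n-2}\,b^2}{\log(R/\rho)} .\]
\end{lem}

\begin{proof}
Let $\nu$ be Lebesgue measure on $T$, normalized to have mass one. Then
\begin{equation}\label{growth}
\nu(B(y,r))\le C(r/\rho)^d,\quad y\in\real^n,\quad r>0 .
\end{equation}
This is clear if $T=B$ or $r\ge\rho$. Otherwise each child has mass at most $C\delta^d$.
The counting estimate gives \eqref{growth} for $r\ge\delta\rho$. For smaller $r$ the left
side is at most $C\delta^d(r/\delta\rho)^n$, and $n\ge d$.

Let $\psi\in H^1_0(U)$ solve $-\Delta\psi=\nu$. The Green function of the Laplacian in $U$
is at most $C|x-y|^{2-n}$ if $n\ge3$, and at most $C\log(2R/|x-y|)$ if $n=2$.
Since $d>n-2$, \eqref{growth} gives $\psi\le C\rho^{2-n}\log(R/\rho)$ in both cases.
The same bound holds for $\int|\nabla\psi|^2=\int\psi\,d\nu$. Now apply the Cauchy-Schwarz
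inequality to $b\le\int v\,d\nu=\int\nabla v\cdot\nabla\psi$.
\end{proof}

\section{Currents}

This section adapts the test function definition of current in \cite{Carlson} to
the tree of balls. The current drawn by a thick set is comparable to the size of the
voltage on a surrounding sphere, after scaling. Symmetry of the form $Q$ then converts
estimates for currents into estimates for harmonic measure.

\subsection{Currents and voltages}

For each tree ball $B$ of radius $\rho$, fix $\phi_B\in C_c^\infty(2B)$ with
$0\le\phi_B\le1$, $\phi_B=1$ on $\frac32B$, and $|\nabla\phi_B|\le C/\rho$.
If $f$ is a solution in $3B\setminus B$, its current through $B$ is
\[ \Lambda(f,B)=-Q(f,\phi_B).\]
For $f\ge0$, the inequalities of Caccioppoli and Harnack in the shell $3B\setminus B$ give
\begin{equation}\label{upper}
|\Lambda(f,B)|\le C\rho^{n-2}\min_{\partial(2B)}f .
\end{equation}
If $f\ge0$ is a solution in the larger shell $5B\setminus B$, there is also a bound
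\begin{equation}\label{harnack}
\max_\Sigma f\le H\min_\Sigma f,\quad \Sigma=\partial(2B)\cup\partial(3B),
\end{equation}
with $H=H(n,\kappa)\ge1$. Lower bounds for currents come from the next lemma.

\begin{lem}\label{plates}
Let $V$ be a bounded open set whose boundary consists of finitely many disjoint spheres,
divided into two groups $P_0$ and $P_1$. Let $w$ be the solution equal to $0$ on $P_0$ and
$1$ on $P_1$. If $f\in H^1(V)\cap C(\overline V)$ is a solution with $f=0$ on $P_0$ and
$f\ge a\ge0$ on $P_1$, then $Q_V(f,w)\ge aQ_V(w)$.
\end{lem}

\begin{proof}
The function $g=f-aw$ vanishes on $P_0$, and is nonnegative by the maximum principle.
For $\epsilon>0$ the function $\min(w+\epsilon g,1)$ has the same boundary values as $w$, so
\[ Q_V(w)\le Q_V(\min(w+\epsilon g,1))\le Q_V(w+\epsilon g).\]
Letting $\epsilon\to0$ gives $Q_V(g,w)\ge0$.
\end{proof}

Suppose $F\subset B$ is a finite union of disjoint closed balls. Let $w_{B,F}$ be the
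continuous function on $\overline{3B}$ which is $0$ on $F$, is $1$ on $\partial(3B)$, and
is a solution in between. If $F$ is empty, then $w_{B,F}=1$. Define
\[ \capa_B(F)=Q_{3B}(w_{B,F}).\]
Comparison with $1-\phi_B$ shows that $\capa_B(F)\le C_0\rho^{n-2}$.

\begin{lem}\label{thick}
Suppose $T$ is thick in $B$. If $f\in H^1(3B)\cap C(\overline{3B})$ is nonnegative,
vanishes on $T$, and is a solution in $3B\setminus T$, then
\begin{equation}\label{lower}
\Lambda(f,B)\ge c\rho^{n-2}\min_{\partial(3B)}f .
\end{equation}
Moreover $w_{B,T}\le1-c_1$ on $B$.
\end{lem}

\begin{proof}
Write $w=w_{B,T}$. By \lemref{frostman}, $Q(w)=Q(1-w)\ge c\rho^{n-2}$.
The function $\phi_B-(1-w)$ vanishes on $T\cup\partial(3B)$, so $\Lambda(f,B)=Q(f,w)$.
\lemref{plates} gives \eqref{lower}.

In particular $|\Lambda(1-w,B)|=\Lambda(w,B)\ge c\rho^{n-2}$. By \eqref{upper},
$1-w\ge c_1$ on $\partial(2B)$. The maximum principle extends this bound to $2B$.
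\end{proof}

\subsection{Clopen sets and harmonic measure}

Put $D=5B_0$. For a compact set $E\subset B_0$, the {\it voltage} of $E$ is the solution $u$
in $D\setminus E$ with
\[ u-(1-\phi_{B_0})\in H^1_0(D\setminus E).\]
Thus $0\le u\le1$, with boundary values $0$ on $E$ and $1$ on $\partial D$, and
$\Lambda(u,B_0)=Q_D(u)$. If a tree ball $B$ satisfies $E\cap3B\subset B$, then $E\cap B$ is
clopen in $E$, and $\phi_B$ restricts to its characteristic function.

\begin{prop}\label{symmetry}
Let $u$ be the voltage of $E$, and assume $\Lambda(u,B_0)>0$. If $E\cap3B\subset B$, then
\[ c\,\Lambda(u,B)\le\omega^x(E\cap B)\le C\,\frac{\Lambda(u,B)}{\Lambda(u,B_0)},\quad |x|=3 .\]
\end{prop}

\begin{proof}
Let $h(x)=\omega^x_{D\setminus E}(E\cap B)$. This is the solution with
$h-\phi_B\in H^1_0(D\setminus E)$. Using first the equation for $u$ and then the equation for $h$,
\begin{equation}\label{recip}
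\Lambda(u,B)=-Q_D(u,h)=Q_D(h,\phi_{B_0})=-\Lambda(h,B_0).
\end{equation}
By \eqref{upper} and \eqref{harnack}, the right side is at most $Ch(x)$ for $|x|=3$.

For the reverse bound, let $p$ be $1$ on $\overline{3B_0}$, $0$ on $\partial D$, and a solution
in the shell $V$ between them. Since $p-\phi_{B_0}\in H^1_0(D\setminus B_0)$,
\lemref{plates} and \lemref{frostman} give
\[ Q_D(h,\phi_{B_0})=Q_V(h,p)\ge Q_V(p)\min_{\partial(3B_0)}h\ge c\,h(x),\quad |x|=3 .\]
Thus $h$ is comparable to $\Lambda(u,B)$ on $\partial(3B_0)$.

For $R>5$ put $h_R(x)=\omega^x_{B(0,R)\setminus E}(E\cap B)$. Then $h\le h_R$, which proves
the first inequality of the proposition. Let $m$ be the maximum of $h_R$ on $\partial(3B_0)$.
The maximum principle gives $h_R\le m$ on $\partial D$, and then $h_R\le h+mu$ in
$D\setminus E$. Applying \eqref{upper} and \eqref{harnack} to $1-u$ shows that
$1-u\ge c\Lambda(u,B_0)$ on $\partial(3B_0)$. Evaluation at a point where $h_R=m$ yields
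\[ c\,m\,\Lambda(u,B_0)\le C\Lambda(u,B).\]
Let $R\to\infty$ to finish the proof.
\end{proof}

\section{Selecting balls}

Everything in this section takes place inside $3B$, for one tree ball $B$ of radius $\rho$.
The change in capacity caused by a single child is estimated first. This estimate turns
the extremality of a family of children into pointwise bounds for its potential.
A minimum problem gives an upper bound, and a maximum problem then gives matching upper
and lower bounds at a prescribed level.

\subsection{The effect of one child}

\begin{lem}\label{gain}
Let $B'$ be a child of $B$, and let $T$ be thick in $B'$. Let $F$ be a finite union of disjoint
closed balls, each contained in some other child of $B$. Put
\[ f=w_{B,F},\quad g=w_{B,F\cup T},\quad \Gamma=\capa_B(F\cup T)-\capa_B(F).\]
Then $0\le g\le f$, and
\begin{equation}\label{gaineq}
\frac{c}{\ell}\,\Bigl(\sup_{3B'}f\Bigr)^2\le\frac{\Gamma}{(\delta\rho)^{n-2}}
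\le C\ell\,\Bigl(\sup_{3B'}g\Bigr)^2 .
\end{equation}
\end{lem}

\begin{proof}
The maximum principle gives $0\le g\le f$. The difference $v=f-g$ vanishes on
$F\cup\partial(3B)$, so $Q(f,v)=0$ and
\[ \Gamma=Q(f-v)-Q(f)=Q(v)=-Q(g,v).\]
Write $a=\sup_{3B'}f$ and $b=\sup_{3B'}g$. Since $f$ is a nonnegative solution in $5B'$,
Harnack's inequality gives $v=f\ge ca$ on $T$. \lemref{frostman} with $U=3B$ now proves
the first inequality in \eqref{gaineq}.

The function $v-\phi_{B'}f$ vanishes on $F\cup T\cup\partial(3B)$, so
$\Gamma=-Q(g,\phi_{B'}f)$. Caccioppoli's inequality holds for $f$ in $3B'$. It holds
for $g$ as well, since $\eta^2g$ vanishes on $T$ and is an admissible test function for
every $\eta\in C_c^\infty(3B')$. Therefore
\[ \Gamma\le Q_{2B'}(g)^{1/2}\,Q_{2B'}(\phi_{B'}f)^{1/2}\le C(\delta\rho)^{n-2}ab .\]
Together with the first inequality this gives $a\le C\ell b$, and the second inequality follows.
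\end{proof}

\subsection{The minimum problem}

The next lemma is the source of the exponent $\alpha$, and so of the range \eqref{range}.

\begin{lem}\label{cell}
Each tree ball $B$ has a family $\tfam(B)$ of children whose union $T_B$ is thick in $B$, and for which
\[ \sup_{3B'}w_{B,T_B}\le C\sqrt\ell\,\delta^\alpha,\quad B'\in\tfam(B).\]
\end{lem}

\begin{proof}
Put $M=2C_0/c_0$. Among all families $\tfam$ of children, let $\tfam(B)$ minimize
\[ \capa_B\Bigl(\bigcup_{B'\in\tfam}B'\Bigr)-M\rho^{n-2}\delta^d\,\#\tfam .\]
Comparison with the family of all children gives
\[ -M\delta^d\,\#\tfam(B)\le C_0-Mc_0=-C_0 .\]
Thus $\#\tfam(B)\ge c_0\delta^{-d}/2$, and $T_B$ is thick.

Suppose $B'\in\tfam(B)$. By minimality, deleting $B'$ lowers the capacity by at most
$M\rho^{n-2}\delta^d$. \lemref{gain}, with $T=B'$ and $F=T_B\setminus B'$, gives
\[ \frac c\ell\,\Bigl(\sup_{3B'}w_{B,T_B}\Bigr)^2\le M\delta^{d-n+2}=M\delta^{2\alpha}.\]
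\end{proof}

Fix such a family $\tfam(B)$ for every ball of the tree.

\subsection{The maximum problem}

\begin{prop}\label{select}
There is a constant $C_2\ge1$ such that the following holds with $K=C_2\sqrt\ell$.
If $B$ is a tree ball and $\delta^\alpha\le\tau\le1/(2K)$, then there is a nonempty family
$\sfam\subset\tfam(B)$ for which
\[ w=w_{B,F},\quad F=\bigcup_{B'\in\sfam}T_{B'},\]
satisfies
\begin{equation}\label{selup}
w\le K\tau\quad\text{on }\overline{3B'},\quad B'\in\tfam(B),
\end{equation}
\begin{equation}\label{sellow}
w\ge\tau/K\quad\text{on }\partial(3B'),\quad B'\in\sfam .
\end{equation}
\end{prop}

\begin{proof}
Put $\lambda=(\delta\rho)^{n-2}\tau^2$. Among all subfamilies of $\tfam(B)$, including the
empty one, let $\sfam$ maximize
\[ \capa_B\Bigl(\bigcup_{B'\in\sfam}T_{B'}\Bigr)-\lambda\,\#\sfam .\]

If $B'\in\sfam$, deleting $T_{B'}$ lowers the capacity by at least $\lambda$. The second
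inequality in \eqref{gaineq} gives $\sup_{3B'}w\ge c\tau/\sqrt\ell$. This supremum is
attained on $\partial(3B')$, so \eqref{harnack} proves \eqref{sellow} when $C_2$ is large enough.

If $B'\in\tfam(B)\setminus\sfam$, adding $T_{B'}$ raises the capacity by at most $\lambda$.
The first inequality in \eqref{gaineq} gives
\begin{equation}\label{absent}
\sup_{3B'}w\le C\sqrt\ell\,\tau,\quad B'\in\tfam(B)\setminus\sfam .
\end{equation}

To bound $w$ near the selected children, let $m=\max_{T_B}w$. Since $F\subset T_B$,
the maximum principle gives $w\le w_{B,T_B}+m$. By \lemref{cell} and the assumption
$\delta^\alpha\le\tau$,
\begin{equation}\label{near}
\sup_{3B'}w\le m+C\sqrt\ell\,\tau,\quad B'\in\tfam(B).
\end{equation}
If $B'\in\sfam$, then $w$ vanishes on $T_{B'}$ and is a solution in the rest of $3B'$.
The maximum principle and \lemref{thick} improve \eqref{near} to
\[ w\le(m+C\sqrt\ell\,\tau)\,w_{B',T_{B'}}\le(1-c_1)(m+C\sqrt\ell\,\tau)\quad\text{on }B' .\]
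The maximum $m$ is attained either in a selected child, where this last bound applies,
or in an unselected one, where \eqref{absent} applies. In both cases $m\le C\sqrt\ell\,\tau$.
Now \eqref{near} gives \eqref{selup} when $C_2$ is large enough.

Finally, \eqref{selup} shows that $w\le1/2$ on $T_B$, so $\sfam$ is not empty.
\end{proof}

\section{Cantor sets}

The selections of the previous section are now made in every generation. The level $\tau$
is chosen separately in each ball, using the voltage already present there. This keeps the
errors, which are powers of $\ell$, from accumulating. The paper ends with a discussion
of the sharpness of \eqref{range}.

\subsection{Finite approximations}

Fix $s$ satisfying \eqref{range}, and put
\[ \beta=s-n+2,\quad t_k=\delta^{k\beta},\quad L=2HK .\]
Then $0<\beta<\alpha$. Both $K$ and $L$ are constant multiples of $\sqrt{\log(3/\delta)}$,
so for all small $\delta$
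\begin{equation}\label{small}
L\delta^{\alpha-\beta}\le1,\quad K^2\delta^\beta\le1/2 .
\end{equation}

\begin{lem}\label{induct}
For all sufficiently small $\delta$ there are families $\sfam_k$ of balls of generation $k$
with the following properties. First, $\sfam_0=\{B_0\}$, and $\sfam_{k+1}$ is obtained by
choosing a nonempty subfamily of $\tfam(B)$ for each $B\in\sfam_k$. Second, the voltages $u_k$
of the sets $F_k=\bigcup_{B\in\sfam_k}T_B$ satisfy
\begin{equation}\label{level}
t_k/K\le u_k\le Lt_k\quad\text{on }\partial(3B),\quad B\in\sfam_k,
\end{equation}
\begin{equation}\label{step}
0\le u_{k+1}-u_k\le Lt_{k+1}\quad\text{on }D .
\end{equation}
\end{lem}

\begin{proof}
By \lemref{frostman}, $\Lambda(u_0,B_0)=Q_D(u_0)\ge c$. Then \eqref{upper} and
\eqref{harnack} give $c\le u_0\le1$ on $\partial(3B_0)$. So \eqref{level} holds for $k=0$
once $\delta$ is small enough that $K\ge1/c$.

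Assume \eqref{level} holds for $k$. For $B\in\sfam_k$ put
\[ a_B=\min_{\partial(3B)}u_k,\quad \tau_B=t_{k+1}/a_B .\]
By \eqref{level} and \eqref{small},
\[ \delta^\alpha\le\delta^\beta/L\le\tau_B\le K\delta^\beta\le1/(2K).\]
Apply \propref{select} in $B$ with $\tau=\tau_B$, and let $w_B$ be the resulting function.
Let $\sfam_{k+1}$ be the union of the selected families. Then $F_{k+1}\subset F_k$.
With $m=\max_{F_k}u_{k+1}$, the maximum principle gives
\[ 0\le u_{k+1}-u_k\le m\quad\text{on }D .\]

By \eqref{harnack}, $a_B\le u_{k+1}\le Ha_B+m$ on $\partial(3B)$. In $3B$ the functions
$u_{k+1}$ and $w_B$ both vanish on $F_{k+1}\cap 3B$ and are solutions elsewhere. Hence
\[ a_Bw_B\le u_{k+1}\le(Ha_B+m)w_B\quad\text{on }3B .\]
The left inequality and \eqref{sellow} give the lower bound in \eqref{level} for $k+1$.
The right inequality and \eqref{selup} give
\[ u_{k+1}\le HKt_{k+1}+m/2\quad\text{on }\overline{3B'},\quad B'\in\tfam(B),\quad B\in\sfam_k .\]
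These balls cover $F_k$, so $m\le2HKt_{k+1}=Lt_{k+1}$. This proves \eqref{step}.
Substituting the bound for $m$ in the last display gives the upper bound in \eqref{level} for $k+1$.
\end{proof}

\subsection{The limit}

\begin{thm}\label{main}
Let $n\ge2$, let $A$ be real, symmetric, measurable and uniformly elliptic, and let
$X\subset\real^n$ be $d$-regular. If
\[ n-2<s<\frac{d+n-2}{2},\]
then $X$ contains an $s$-regular Cantor set $E$ with the following property. For each
$x\notin E$ there is a number $N$ such that
\begin{equation}\label{compare}
N^{-1}\haus^s(Y)\le\omega^x(Y)\le N\haus^s(Y)\quad\text{for all Borel sets }Y\subset E .
\end{equation}
With $X$ normalized as in Section 2, the voltage $u$ of $E$ satisfies
\begin{equation}\label{green}
N^{-1}\dist(y,E)^{s-n+2}\le u(y)\le N\dist(y,E)^{s-n+2},\quad |y|<3 .
\end{equation}
The regularity constant of $E$, the constant in \eqref{green}, and the constant in
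\eqref{compare} for $|x|=3$ depend only on $n,\kappa,d,C_X$ and $s$.
\end{thm}

\begin{proof}
Take $\delta$ as in \lemref{induct}, and let $E=\bigcap_kF_k$. Each ball of $\sfam_k$ meets $E$,
and these disjoint balls cover $E$. Thus $E$ is compact and totally disconnected.
Its points are limits of centers of tree balls, so $E\subset X$.

Since $\delta^\beta\le1/2$, \eqref{step} shows that $u_k$ converges uniformly to a function $u$ with
\begin{equation}\label{tail}
0\le u-u_k\le2Lt_{k+1}.
\end{equation}
The limit is a solution in $D\setminus E$. The functions $u_k-(1-\phi_{B_0})$ belong to
$H^1_0(D\setminus E)$, and they are bounded there because $Q_D(u_k)\le Q_D(\phi_{B_0})$.
By weak convergence, $u$ is the voltage of $E$. From \eqref{level} and \eqref{tail},
\begin{equation}\label{limlevel}
t_k/K\le u\le2Lt_k\quad\text{on }\partial(3B),\quad B\in\sfam_k .
\end{equation}

The next step is to estimate the current through $B\in\sfam_k$. Its radius $\rho=\delta^k$
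satisfies $\rho^{n-2}t_k=\rho^s$. The upper bound $\Lambda(u,B)\le CL\rho^s$ follows from
\eqref{upper}, \eqref{harnack} and \eqref{limlevel}. For a lower bound, apply \eqref{lower}
to $u_k$ and \eqref{upper} to $u-u_k$. The result is
\[ \Lambda(u,B)=\Lambda(u_k,B)+\Lambda(u-u_k,B)\ge\Bigl(\frac cK-CL\delta^\beta\Bigr)\rho^s .\]
Since $KL\delta^\beta\to0$ as $\delta\to0$, one may fix $\delta$ so small that the factor in
parentheses is at least $c/(2K)$. The choice depends only on $n,\kappa,d,C_X$ and $s$.
From now on $\approx$ denotes comparability with constants depending on these five quantities.

It has been shown that $\Lambda(u,B)\approx\delta^{ks}$ for all $B\in\sfam_k$, including
$B=B_0$. \propref{symmetry} gives
\[ \omega^x(E\cap B)\approx\delta^{ks},\quad B\in\sfam_k,\quad |x|=3 .\]
Suppose $y\in E$ and $\delta^{k+1}<r\le\delta^k$. The ball $B(y,r)$ meets only one member
of $\sfam_k$, and it contains the member of $\sfam_{k+2}$ in which $y$ lies. Hence
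\[ \omega^x(E\cap B(y,r))\approx r^s,\quad y\in E,\quad 0<r\le1 .\]
By the density theorem \cite[Theorem 6.9]{Mattila}, $\omega^x\approx\haus^s|_E$.
So $E$ is $s$-regular. It has no isolated points since $s>0$, and is therefore a Cantor set.
The complement of $E$ is connected, being an increasing union of complements of finitely
many disjoint closed balls. Harnack's inequality extends \eqref{compare} to every pole.

Finally, suppose $y\in3B_0\setminus E$. Let $k$ be the largest index such that $y\in3B$ for
some $B\in\sfam_k$. Then $2\delta^{k+1}\le\dist(y,E)\le4\delta^k$. The point $y$ lies in the
region obtained from $3B$ by removing the balls $3B'$ with $B'\in\sfam_{k+1}$.
The maximum principle in this region and \eqref{limlevel} give $u(y)\approx t_k$,
which is \eqref{green}.
\end{proof}

\subsection{Sharpness}

The following published results concern the Laplacian. If a domain in $\real^n$ has an
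$s$-regular boundary with $n-1<s\le n$, then its harmonic measure has dimension less than $s$.
For $s=n$ this is contained in \cite{Bourgain}. For $s<n$ it follows from the theorem of
\cite{Azzam}, whose hypothesis of uniform non-flatness is automatic when $s>n-1$.
If $E$ is a compact $s$-regular subset of a hyperplane with $n-3/2\le s<n-1$, then the
harmonic measure of $\real^n\setminus E$ has dimension less than $s$ \cite{Tolsa24}.

\begin{thm}\label{classify}
Consider the Laplacian on domains in $\real^n$, $n\ge2$, whose boundary is compact, nonpolar
and $s$-regular. Such a domain with harmonic measure of dimension $s$ exists if and only if
\[ n-2<s\le n-1 .\]
For $s<n-1$, such a domain with boundary in a hyperplane exists if and only if
\[ n-2<s<n-3/2 .\]
In both cases there are examples whose harmonic measure is comparable to Hausdorff measure.
\end{thm}

\begin{proof}
Compact sets of finite $\haus^{n-2}$ measure are polar, so $s>n-2$ is necessary.
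The upper restrictions are the results just quoted. A ball is an example with $s=n-1$.
All remaining examples come from \thmref{main}, with $X=\real^n$ for the first assertion
and $X$ a hyperplane for the second.
\end{proof}

In the plane, the range \eqref{range} is also sharp for the intermediate values of $d$.

\begin{prop}
Let $n=2$ and $1<d<2$. There are a $d$-regular set $X$ and a symmetric uniformly elliptic
matrix $A$ such that, for $d/2\le s<d$, every compact $s$-regular subset of $X$ has
harmonic measure of dimension less than $s$.
\end{prop}

\begin{proof}
A curve of von Koch type provides a map $f:\real\to\real^2$ for which $|f(x)-f(y)|$ is
comparable to $|x-y|^{1/d}$; see \cite{Assouad}. This map is quasisymmetric, so it extends
to a quasiconformal homeomorphism of the plane \cite{Tukia}. Put $X=f(\real)$ and
\[ A=\frac{Df\,Df^T}{|\det Df|}\circ f^{-1}.\]
Then $X$ is $d$-regular, $A$ is symmetric and uniformly elliptic, and $h$ is a solution
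exactly when $h\circ f$ is harmonic. If $E\subset X$ is compact and $s$-regular, then
$f^{-1}(E)\subset\real$ is $(s/d)$-regular with $1/2\le s/d<1$. By \cite{Tolsa24}, its classical
harmonic measure has dimension less than $s/d$. The map $f$ carries this measure to the
harmonic measure of $E$ for $A$, and multiplies the dimensions of subsets of $\real$ by $d$.
\end{proof}

\end{document}
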